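\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\TD}{TD}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\Ohat}{\widehat O}
\newcommand{\Otil}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Close}{\textsc{Close}}
\newcommand{\Far}{\textsc{Far}}

\title{A Sublinear-Time Approximation Scheme for Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

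\begin{document}
\maketitle

\begin{abstract}
\noindent
In the $(k,K)$-gap edit distance problem, we have random access to two strings of length $n$ and must decide whether their edit distance is at most $k$ or more than $K$. The known truly sublinear-time algorithms all need a gap $K/k$ that grows with the input. Bringmann, Cassis, Fischer and Kociumaka [SODA~'24] achieved a subpolynomial gap in time $O(n/k+k^{2+o(1)})$. They asked whether some constant gap is possible in time $n^{o(1)}\cdot(n/k+\poly(k))$.

We show that \emph{every} constant gap is possible, with the same polynomial. For each fixed $\eps>0$, we solve the $(k,(1+\eps)k)$-gap problem in time $n^{o(1)}\cdot(n/k+k^2)$. This is truly sublinear for $n^{\Omega(1)}\le k\le n^{1/2-\Omega(1)}$. For $k\le n^{1/3}$ it is unconditionally optimal up to the factor $n^{o(1)}$, so in this range an approximation scheme for edit distance costs essentially as much as one for Hamming distance.

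We also prove that a polynomial term in $k$ is necessary. Under the Strong Exponential Time Hypothesis, every constant gap below $3$ requires time $k^{1-o(1)}$. For $k\ge n^{1/2+\Omega(1)}$, this is polynomially larger than the known lower bound of roughly $n/k+\sqrt n$.
\end{abstract}

\section{Introduction}
The \emph{edit distance} $\ED(X,Y)$ counts the fewest insertions, deletions and substitutions that turn a string $X$ into a string $Y$. For strings of length $n$ at distance $k$, it can be computed exactly in time $O(n+k^2)$~\cite{LV88}, and the exponent $2$ is optimal under the Strong Exponential Time Hypothesis (SETH)~\cite{BI18}. When two long strings are similar, nearly all of this time goes into reading them. It is therefore natural to ask how accurately the distance can be determined from a small part of the input.

We show that the reading cost can be lowered from $n$ to $\Ohat(n/k)$ while losing only a factor $1+\eps$ in accuracy.\footnote{We write $\Ohat(\cdot)$ and $\widehat\Omega(\cdot)$ to hide factors $n^{o(1)}$, and $\Otil(\cdot)$ to hide factors $\polylog(n)$. The accuracy $\eps$ is a constant.}

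\subsection{Previous Work}
For algorithms that read everything, the approximation factor achievable in close to linear time fell from polylogarithmic~\cite{AKO10} to constant~\cite{AN20}, following the subquadratic algorithm of~\cite{CDGKS20}. Mao and Rubinstein~\cite{MR26} reached the factor $1+\eps$ in time $n^2/2^{\log^{\Omega(1)}n}$. A recent preprint of OpenAI~\cite{OAI26} reaches it in time $n^{1+o(1)}$.

Sublinear algorithms have lagged behind. They are usually stated for the \emph{$(k,K)$-gap} problem of distinguishing $\ED(X,Y)\le k$ from $\ED(X,Y)>K$. A long sequence of results handles polynomial gaps~\cite{BEK03,AO12,GKS19,KS20,BCR20,GKKS22}. Bringmann, Cassis, Fischer and Nakos~\cite{BCFN22} first achieved a subpolynomial gap, in time $\Ohat(n/k+k^4)$. Bringmann, Cassis, Fischer and Kociumaka~\cite{BCFK24} improved the time to $\Ohat(n/k+k^2)$. See Table~\ref{tab}, and~\cite{HKNS26} for a recent account. Both algorithms approximate the tree distance of Andoni, Krauthgamer and Onak~\cite{AKO10}, which already loses a polylogarithmic factor. This led the authors of~\cite{BCFK24} to pose the following problem.
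\begin{center}
\emph{Question 1: Is a constant gap achievable in time $\Ohat(n/k+\poly(k))$?}
\end{center}
To our knowledge, no truly sublinear algorithm was known for any constant gap and any range of $k$.

On the other side, the best known lower bound for small gaps is $\widehat\Omega(n/k+\sqrt n)$~\cite{BEK03,AN10}. It counts only queries. The other open problem in~\cite{BCFK24}, stated there for subpolynomial gaps, asks whether this bound can be matched or raised.
\begin{center}
\emph{Question 2: Can gap edit distance require more time than $\Ohat(n/k+\sqrt n)$?}
\end{center}

\begin{table}[t]
\caption{Randomized algorithms for $(k,K)$-gap edit distance, and our lower bound. Here $\delta,\eps>0$ are arbitrary constants.}\label{tab}
\centering\small\medskip
\begin{tabular}{lll}
\toprule
Source & Running time & Threshold $K$\\
\midrule
Goldenberg, Kociumaka, Krauthgamer, Saha~\cite{GKKS22} & $\Otil(n\sqrt k/K)$ & $\ge k^{3/2}$\\
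Bringmann, Cassis, Fischer, Nakos~\cite{BCFN22} & $\Ohat(n/k+k^4)$ & $k^{1+o(1)}$\\
Bringmann, Cassis, Fischer, Kociumaka~\cite{BCFK24} & $\Ohat(n/k+k^2)$ & $k^{1+o(1)}$\\
Bringmann, Cassis, Fischer, Kociumaka~\cite{BCFK24} & $O(n/k^{1-\delta}+k^{2+\delta})$ & $k(\log k)^{O(1/\delta)}$\\
Andoni, Nosatzki~\cite{AN20} & $O(n^{1+\delta})$ & $O_\delta(k)$\\
OpenAI~\cite{OAI26} & $\Ohat(n)$ & $(1+\eps)k$\\
\emph{This work (Theorem~\ref{thm:main})} & $\Ohat(n/k+k^2)$ & $(1+\eps)k$\\
\emph{This work (Theorem~\ref{thm:lower})} & not $O(k^{1-\delta})$, under SETH & $(3-\eps)k$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results}
Our main result answers Question~1 with a gap arbitrarily close to one.

\begin{theorem}[Main Theorem]\label{thm:main}
For every constant $\eps>0$, the $(k,(1+\eps)k)$-gap edit distance problem on strings of length $n$ can be solved with probability at least $2/3$ in time $\Ohat(n/k+k^2)$.
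\end{theorem}

Up to a subpolynomial factor, this is the running time of~\cite{BCFK24}, with the gap reduced from $2^{\Theta(\sqrt{\log k\log\log k})}$ to $1+\eps$. Distinguishing $0^n$ from a string with $\Theta(k)$ randomly placed ones takes $\Omega(n/k)$ queries, so the theorem is almost optimal for all $k\le n^{1/3}$. The threshold need not be known in advance.

\begin{corollary}[Approximation Scheme]\label{cor}
For every constant $\eps>0$, with high probability we can compute a $(1+\eps)$-approximation of $k=\ED(X,Y)$ for strings of length $n$ in time $\Ohat(n/(k+1)+k^2)$.
\end{corollary}

Our second result answers Question~2 for all gaps below $3$.

\begin{theorem}[Conditional Lower Bound]\label{thm:lower}
Assume SETH for randomized algorithms. Let $1\le c<3$, $0<\tau<1$ and $\delta>0$ be constants. Then no algorithm solves the $(k,ck)$-gap edit distance problem for $k=\Theta(n^\tau)$ in time $O(k^{1-\delta})$.
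\end{theorem}

Thus, for these gaps, the term $k^2$ in Theorem~\ref{thm:main} cannot be replaced by $\sqrt n$ or by $k^{1-\delta}$. Conditional lower bounds on the time of sublinear algorithms, as opposed to their query complexity, were recently studied for other problems in~\cite{FPR25}.

\subsection{Technical Overview}
Suppose that $X$ and $Y$ consist of zeros apart from about $k$ scattered symbols. Finding one such symbol takes $n/k$ queries, so we will see only $n^{o(1)}$ of them. Nevertheless, we must estimate the cost of the best alignment of all of them. Hence we cannot shrink the instance to size $\poly(k)$ and call a known algorithm. We have to sample inside the dynamic program.

\paragraph{Starting Point: Refinement in Few Rounds}
Partition $X$ by an $M$-ary tree of depth $d$. A \emph{box} asks for the edit distance between the substring at a node and a substring of $Y$. Its value is a minimum, over \emph{routes} through the $M$ children, of a sum of child values. There are exponentially many routes in $M$, so a small sample of children cannot identify the best one.

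We adopt the following strategy of~\cite{OAI26}, which builds on a deviation argument of~\cite{MR26}. A table of coarse upper bounds is improved in rounds. Averaging some preliminary rounds gives a \emph{proxy} for the costs. At most nodes, the shift of an optimal alignment changes nearly in proportion to its proxy cost, which confines its route to a narrow \emph{band}. Within the band, an online learner predicts a good route from earlier rounds. As a result, $o(d)$ rounds suffice. We prove everything we need from this strategy, and do not rely on any result of~\cite{OAI26}. The recursion of~\cite{OAI26} visits about $M^d\approx n$ subproblems. Two new ingredients make ours sublinear.

\paragraph{Ingredient 1: Sampling an Entire Round}
We define each round as an exact computation in which a box depends on the current values of its children through a single sum. We then evaluate this computation by sampling. We can afford $M^{o(1)}$ overhead per level, yet the error per level must be far below $1/d$, and $d$ is much larger than $M$.

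The solution is to measure the error on \emph{square roots}, asking that $|\sqrt Z-\sqrt G|\le\sqrt\mu$ for an estimate $Z$ of a value $G$. This guarantee passes through minima and averages without loss. It passes through a sum with overhead $\polylog(M)$ and with no multiplicative error (Lemma~\ref{lem:sqrt}). Moreover, the precision $\mu$ demanded from a node does not depend on the box being evaluated. All boxes therefore share their samples, and $\Ex[1/\mu]=\Ohat(1/k)$ at every node. This gives the term $n/k$.

\paragraph{Ingredient 2: Few Boxes Matter}
The leaves of our tree are blocks of length $\Otil(k)$. After the splitting step of~\cite{BCFK24}, almost all blocks are periodic, and sampling certifies that a block is close to one of $\Ohat(k)$ preprocessed strings. A leaf box of cost about $D$ can then be evaluated in time $D^2$. This is too slow for all sampled boxes.

We show that within a round it suffices to follow child boxes that inherit the \emph{slope} of their parent, meaning its ratio of shift to proxy cost. With this restriction, only $\Ohat((k/D)^2)$ boxes of scale $D$ are ever needed (Lemma~\ref{lem:weight}). This gives the term $k^2$.

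\paragraph{The Lower Bound}
From a formula with $r$ variables, we implicitly define two strings of $2^{r+o(r)}$ blocks. Block $i$ of $X$ is close to block $j$ of $Y$ if $j-i$ encodes a satisfying assignment, and almost three times as far otherwise. One satisfying assignment then yields a shift that makes almost \emph{all} blocks close. The strings are too long to write down, but a sublinear algorithm only needs random access to them.

\subsection{Open Questions}
\begin{enumerate}
\item For $n^{1/3}\ll k\ll n$, our bounds do not match. Is $\Ohat(n/k+k)$ the right running time for the gap $1+\eps$?
\item Theorem~\ref{thm:lower} says nothing about gaps of $3$ or more, and in particular nothing about subpolynomial gaps. Does some constant gap admit time $\Ohat(n/k)+O(k^{1-\delta})$?
\end{enumerate}

\subsection{Outline}
Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:main} reduces Theorem~\ref{thm:main} to strings of bounded block periodicity, and Section~\ref{sec:bp} solves that case. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read independently.

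\section{Preliminaries}\label{sec:prelim}
Throughout, $n$ is the length of the original input and is sufficiently large in terms of $\eps<1$. We assume $k\le n$. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. The letter $Q$ stands for a quantity of the form $2^{O((\log\log n)^2)}$, possibly a different one at each occurrence.

\paragraph*{Strings}
We write $X[i\dd j)$ for the fragment $X[i]\cdots X[j-1]$. The \emph{block periodicity} $\BP_k(X)$ is the least number of pieces in a partition of $X$ into fragments with period at most $k$. For the gap problem, the answers are \Close{} and \Far{}. We use three standard facts. Edit distance is subadditive under concatenation. Removing the first (or last) character of both strings does not increase it. Removing a common prefix or suffix does not change it.

\paragraph*{Machine Model}
We use the word RAM with random access to the input and an alphabet of polynomial size. The only irrational numbers in our algorithm are exponentials and square roots. Evaluating them to $\polylog(n)$ bits causes errors far below all our tolerances, so we treat them as exact.

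\paragraph*{Known Tools}
The next three lemmas are from~\cite{BCFK24}. The first is their Splitting Lemma with $\delta=0.01$ and $K=\Theta(k\log n)$. The other two are their Main Theorem and their pattern matching lemma, which is based on~\cite{KMS23}. In both, we set their parameter $\Delta$ to the minimum of $n^{1/\log\log n}$ and the string length, and amplify the success probability.

\begin{lemma}[Splitting]\label{lem:split}
Given strings $X,Y$ of length $n$ and $k\ge2$, in expected time $\Otil(n/k)$ one can compute partitions $X=X_1\cdots X_s$ and $Y=Y_1\cdots Y_s$ with the following property. If $\ED(X,Y)\le k$, then with probability at least $0.98$ we have $\sum_i\ED(X_i,Y_i)=\ED(X,Y)$ and $\BP_k(X_i)=O(k\log n)$ for all $i$.
\end{lemma}

\begin{lemma}[Coarse Gap]\label{lem:coarse}
There is $A\le Q$ such that, for $k\ge1$ and $K\ge Ak$, the $(k,K)$-gap problem on strings of length $m\le n$ can be solved w.h.p.\ in time $\Ohat(m/K+kK)$.
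\end{lemma}

\begin{lemma}[All Shifts]\label{lem:pm}
Given strings with $|U|\le|V|\le n^2$, one can w.h.p.\ compute $Q$-factor approximations of $\ED(U,V[i\dd i+|U|))$ for all $i$ in total time $\Ohat(|V|)$.
\end{lemma}

\begin{lemma}[Landau--Vishkin~\cite{LV88}]\label{lem:lv}
After preprocessing two strings in near-linear time, one can compute $\min(\ED(U,V),D)$ for any fragments $U,V$ of them in time $O(1+D^2)$.
\end{lemma}

\begin{lemma}[Precision Sampling~\cite{AKO10,And17}]\label{lem:psl}
For $1/\log n\le\gamma\le1$, there are an efficiently samplable distribution on $(0,1]$ with $\Ex[1/u]\le\polylog(n)$ and an $\Otil(s)$-time procedure \textsc{Recover} with the following property. Fix $a_1,\dots,a_s\ge0$ with sum $a$, where $s\le\poly(n)$, and fix $A\ge1$ and $\mu>0$. Draw $u_1,\dots,u_s$ independently. Then w.h.p., given the $u_i$ and any estimates with $a_i/A-\mu u_i\le\tilde a_i\le Aa_i+\mu u_i$, \textsc{Recover} returns a value between $a/((1+\gamma)A)-\mu$ and $(1+\gamma)Aa+\mu$.
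\end{lemma}

The usual statement (see~\cite{BCFK24}) bounds $\Ex[1/u]$ conditioned on a high-probability event. Raising all samples below $n^{-c}$ to $n^{-c}$ removes the conditioning.

\section{Approximation Scheme}\label{sec:main}
In this section we derive Theorem~\ref{thm:main} from the following lemma, which is proved in Section~\ref{sec:bp}.

\begin{lemma}[Scheme for Bounded Block Periodicity]\label{lem:bp}
Fix $\eps>0$. There is an algorithm that, given strings $X,Y$ of length at most $n$, an integer $k\le4n$ and a power of two $1\le D_0\le k$, returns a value $y$ such that w.h.p.
\begin{enumerate}
\item $y\ge\ED(X,Y)$, and
\item $y\le\ED(X,Y)+\eps D_0$ if $\ED(X,Y)\le D_0$.
\end{enumerate}
If $\ED(X,Y)\le k$ and $\BP_k(X)\le B$, its expected running time is $\Ohat(|X|/D_0+k(B+k))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=1$ use Lemma~\ref{lem:lv}. Otherwise, split the strings by Lemma~\ref{lem:split}, and let $e_i=\ED(X_i,Y_i)$ and $n_i=|X_i|+|Y_i|$. Set $\gamma=\eps/10$, draw $u_i$ as in Lemma~\ref{lem:psl}, and let $\mu_i=\gamma ku_i$. We estimate $a_i=\min(e_i,2k)$ in three steps, with $A$ as in Lemma~\ref{lem:coarse}.
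\begin{enumerate}
\item If $|X_i|=|Y_i|$, compare $\Otil(1+n_i/\mu_i)$ random positions. If there is no mismatch, return $0$.
\item Pad the shorter string with a fresh symbol to equal length. The resulting distance lies in $[e_i,2e_i]$. Solve the $(k',\mu_i)$-gap problem for $k'=1,2,4,\ldots\le\mu_i/A$, and return $0$ at the first answer \Close{}.
\item Run Lemma~\ref{lem:bp} on $X_i,Y_i$, with accuracy $\gamma/2$ and parameter $4k$, for all powers of two $D_0$ between $\max(1,\mu_i/(4A))$ and $4k$. Return the minimum of the results and $2k$.
\end{enumerate}

\emph{Correctness.} The following statements hold w.h.p. If Step 1 or 2 returns $0$, then $e_i\le\mu_i$. If we reach Step 3, then $e_i\ge\max(1,\mu_i/(4A))$. In that case the result is at least $a_i$, and it is at most $(1+\gamma)a_i$: either $a_i=2k$, or some run has $e_i\le D_0<2e_i$. Hence \textsc{Recover} estimates $\sum_ia_i$ with multiplicative error $(1+\gamma)^2$ and additive error $\gamma k$.

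If $\ED(X,Y)\le k$ and the splitting succeeds, the estimate is at most $(1+0.4\eps)k$. If $\ED(X,Y)>(1+\eps)k$, then $\sum_ia_i>(1+\eps)k$ by subadditivity, and the estimate is at least $(1+0.5\eps)k$. We answer accordingly.

\emph{Running time.} Suppose that $\ED(X,Y)\le k$ and the splitting succeeds. Pieces with $e_i=0$ stop in Step 1, and Step 2 only tries values $k'\le4e_i$. The first two steps thus take time $\Ohat(1+n_i/\mu_i+e_ik)$. Step 3 takes time $\Ohat(n_i/\mu_i+k^2)$. It is reached only if $\mu_i\le4Ae_i$, which has probability $\Ohat(e_i/k)$ by Markov's inequality for $1/u_i$. Since $\Ex[1/\mu_i]=\Otil(1/k)$ and $\sum_ie_i\le k$, the expected total is $\Ohat(n/k+k^2)$.

We stop after $100$ times this bound and answer \Far{}. This is harmless for far instances, and it adds only a small constant to the error probability for close ones.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
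Amplify Theorem~\ref{thm:main} and run it with accuracy $\eps/3$, starting at threshold $n^{1/3}$. Multiply the threshold by $1+\eps/3$ after \Far{} and divide it after \Close{}, until the answer changes. (If the threshold drops below $1$, compute the distance exactly.) The last two answers determine $k=\ED(X,Y)$ up to a factor $(1+\eps/3)^2\le1+\eps$. All thresholds lie between $n^{1/3}$ and $\Theta(k+1)$, and $n^{2/3}=O(n/(k+1)+k^2)$.
\end{proof}

\section{Algorithm for Bounded Block Periodicity}\label{sec:bp}
We now prove Lemma~\ref{lem:bp}. Sections~\ref{sec:boxes}--\ref{sec:seed} set up a table of coarse estimates. Sections~\ref{sec:pass} and~\ref{sec:correct} show how to refine it. Sections~\ref{sec:sample} and~\ref{sec:time} show how to evaluate one entry of the final table in sublinear time.

\paragraph*{Parameters}
Let $M$ and $\eta$ be the largest powers of two with $M\le(\log n)^{1/20}$ and $\eta\le(\log n)^{-2}$. Set
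\[
d=\lceil\log_Mn\rceil,\qquad T=\lceil d/\sqrt M\rceil,\qquad H=4dk.
\]
Let $\kappa$ be a sufficiently small constant multiple of $\eps$. We will use that
\[
M^{16}\le T\le d,\qquad dM^2\eta=o(1),\qquad \polylog(Q)=M^{o(1)},\qquad Q^M=n^{o(1)}.
\]

\subsection{Boxes and Tables}\label{sec:boxes}
Extend $X$ and $Y$ in both directions by a fresh symbol. Take the lowest complete $M$-ary tree whose leaves, viewed as consecutive \emph{blocks} of length $2H$ starting at position $0$, cover $[0\dd|X|)$. Its height is at most $d$. For a node $v$ spanning $[l\dd r)$ and integers $a,b\in[-H,H]$, let
\[
f_v(a,b)=\ED(X[l\dd r),Y[l+a\dd r+b)).
\]
This function is $1$-Lipschitz in each argument and is at least $|a-b|$. If $v$ has children $v_1,\dots,v_M$, then
\begin{equation}\label{eq:sub}
f_v(s_0,s_M)\le\sum_{i=1}^Mf_{v_i}(s_{i-1},s_i).
\end{equation}
If $|a|+f_v(a,b)\le H$, then cutting an optimal alignment gives $a=s_0,\dots,s_M=b$ for which~\eqref{eq:sub} is an equality and $|s_i-a|\le f_v(a,b)$.

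Let $\Gamma_D$ be the set of multiples of $\max(1,\eta D)$. Rounding an integer to $\Gamma_D$ moves it by at most $\eta D$.

\begin{definition}[Boxes and Tables]
A \emph{box} at a node $v$ of depth $j$ is a tuple $\alpha=(v,D,a,b)$. Its \emph{scale} $D\in[\eta^jD_0,D_0]$ is a power of two, possibly below $1$. Its \emph{endpoints} $a,b\in\Gamma_D$ satisfy $|a|\le3jk$ and $|a-b|\le2D$. We write $f(\alpha)=f_v(a,b)$. The box is \emph{fit} if $f(\alpha)\le c_jD$, where $c_j=1+2\eta(j+1)\le2$.

A \emph{table} $y$ assigns a number to each box. It has \emph{excess} $E$ if $y(\alpha)\ge f(\alpha)$ for all boxes and $y(\alpha)\le f(\alpha)+E\cdot D$ for all fit boxes.
\end{definition}

Our goal is a table of excess $\eps/2$. Given one, let $b$ be $|Y|-|X|$ rounded to $\Gamma_{D_0}$, and return $y(\alpha_0)+\eta D_0$ for $\alpha_0=(\mathrm{root},D_0,0,b)$. (If the lengths differ by more than $D_0$, return $\infty$.) Since $|f(\alpha_0)-\ED(X,Y)|\le\eta D_0$, this satisfies both guarantees of Lemma~\ref{lem:bp}. All tables are evaluated lazily, only at the entries needed for $\alpha_0$.

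\subsection{Accessing the Leaves}\label{sec:leaves}
The \emph{window} of a block $[l\dd r)$ is the string of pairs $(X[i],Y[i])$ for $i\in[l-H\dd r+H)$. It determines the function $f_v$ of the leaf. Call a block \emph{regular} if its window has a period at most $k$.

To \emph{open} a node, read the window of its first block and apply Lemma~\ref{lem:pm} to approximate $f(s,s)$ on that block for all $s$. If the block is regular, extend its window to an infinite string using its smallest period. Preprocess the window, together with $k$ further characters of the extension if there is one, by Lemma~\ref{lem:lv}. Opening takes time $\Ohat(k)$ and is done at most once per node.

\begin{lemma}[Surrogates]\label{lem:surr}
Given a leaf $v$ and $\mu>0$, in time $\Otil(1+k/\mu)$ apart from openings, we obtain a function $\tilde f$ such that $|\tilde f-f_v|\le\mu$ w.h.p. We can compute $\min(\tilde f(a,b),D)$ in time $O(1+D^2)$, and a $Q$-factor approximation of $\tilde f(s,s)$ in constant time. The function $\tilde f$ depends only on the input and on the random choices of this request. If $\ED(X,Y)\le k$ and $\BP_k(X)\le B$, then all requests together open $\Otil(B+k)$ nodes.
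\end{lemma}
\begin{proof}
Walk from the root to $v$, opening each visited node. If its first block is regular, compare the periodic extension with the window of $v$ at $\Otil(1+H/\mu)$ random positions. If there is no mismatch, stop and let $\tilde f$ be the function $f_v$ of the extension. If we never stop, we have opened $v$ itself, and we take $\tilde f=f_v$. W.h.p., an accepted extension differs from the window in at most $\mu/2$ positions, so $|\tilde f-f_v|\le\mu$.

Within an extension of period $p$, the block $v$ is equivalent to the opened block translated by less than $p$ positions. So Lemma~\ref{lem:lv} evaluates $\tilde f$. Moreover, each of the two blocks splits into two parts that are translates, by multiples of $p$, of parts of the other. Their values at $(s,s)$ therefore agree within a factor $2$.

It remains to count openings. Fix an optimal alignment and a partition of the extended string $X$ into $B+2$ periodic pieces. A block is regular unless an edit or a piece boundary lies within distance $O(H)$, because otherwise $Y$ is locally a shift of a periodic fragment of $X$. So $O(B+k)$ blocks are irregular. Consecutive windows overlap in at least $2k$ positions. By the periodicity lemma~\cite{FW65}, consecutive regular blocks thus have the same extension. Hence the walk continues past a node only if the node contains an irregular block, and $O(Md(B+k))$ nodes are opened.
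\end{proof}

\subsection{The Initial Table}\label{sec:seed}
We start from the tree distance of~\cite{AKO10}. For this subsection only, the children of a node are its descendants $\lceil\log\log n\rceil$ levels below, or its leaves if those are closer. The arity is then some $W\le Q$. For integers $s\in[-H,H]$, let $\TD_v(s)=f_v(s,s)$ at leaves, and otherwise
\[
\TD_v(s)=\min_{s'\in[-H,H]}\Big(2|s-s'|+\sum_{w\text{ child of }v}\TD_w(s')\Big).
\]
Each $\TD_v$ is $2$-Lipschitz, and $\TD_v(s)\ge f_v(s,s)$ by induction and~\eqref{eq:sub}.

For a fit box $(v,D,a,b)$, fix an optimal alignment. Suppose that it enters a descendant $w$ at shift $s_w$ and spends $e_w$ there. At a leaf, $\TD_w(s_w)\le2e_w$. At an internal node, $\TD_w(s_w)\le\sum_u\TD_u(s_u)+2We_w$, summing over the children $u$. Adding up the levels gives $\TD_v(a)\le(2Wd+2)f_v(a,b)\le QD$.

Let $A\le Q$ be the approximation factor in Lemma~\ref{lem:surr}. For a node of height $j$, let $A_j=A(1+1/\log n)^j\le2A$. The procedure $\textsc{Seed}(v,\mu)$ returns a function $Z$ with
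\[
\TD_v/A_j-\mu\le Z\le A_j\TD_v+\mu\qquad\text{w.h.p.}
\]
At a leaf, it requests a surrogate with error $\mu/A$. At an internal node, it draws $u_w$ for each child as in Lemma~\ref{lem:psl}, with $\gamma=1/\log n$, and calls $\textsc{Seed}(w,\mu u_w/2)$. It applies \textsc{Recover} to the inner sum for every $s'$ on a grid of spacing $\max(1,\lfloor\mu/(16AW)\rfloor)$, and it minimizes over these $s'$ only.

\textsc{Recover} contributes additive error $\mu/2$. The objective is $(2W+2)$-Lipschitz in $s'$, so the grid contributes at most $\mu/2$ as well, even after multiplication by $A_j$. After two sweeps over the grid, $Z(s)$ is available in constant time. The work at $v$ itself is $\Ohat(1+k/\mu)$.

For a box $\alpha=(v,D,a,b)$, let $Z=\textsc{Seed}(v,D)$ and set $y(\alpha)=2A(Z(a)+D)+|a-b|$. Then $y(\alpha)\ge f_v(a,a)+|a-b|\ge f(\alpha)$, and $y(\alpha)\le QD$ if $\alpha$ is fit. So \emph{w.h.p.\ the initial table has excess $Q$}.

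\subsection{A Refinement Pass}\label{sec:pass}
A pass turns a table $y^0$ of excess $E$, where $\eps/2\le E\le Q$, into a table of excess $E/2$. It computes tables $y^0\ge y^1\ge\dots\ge y^{2T}$, one per \emph{round}. We run $O(\log Q)$ passes.

We need an optimistic version of multiplicative weights~\cite{RS13}, with a correction term in the style of~\cite{SL14}.

\begin{lemma}[Learning Decreasing Losses]\label{lem:learn}
Let $\lambda>0$, and let $\ell_0\ge\dots\ge\ell_T\ge0$ be functions on a finite set $\mathcal B$ with $\max\ell_t-\min\ell_t\le\omega$ for all $t$. One can compute distributions $p_t$ on $\mathcal B$ from $\ell_0,\dots,\ell_{t-1}$ such that, for every $x\in\mathcal B$,
\[
\sum_{t=1}^T\Ex_{p_t}[\ell_t]\le\sum_{t=1}^T\ell_t(x)+\frac{\ln|\mathcal B|}{\lambda}+\lambda\omega\,\ell_0(x).
\]
\end{lemma}
\begin{proof}
Let $c_t=\min(\ell_{t-1}-\ell_t)\ge0$ and $u_t=\ell_{t-1}-\ell_t-c_t$. Then $0\le u_t\le2\omega$ and $\sum_tu_t\le\ell_0$. Define weights $v_0=1$, $w_t=v_{t-1}e^{-\lambda\ell_{t-1}}$ and $v_t=w_t(1+\lambda u_t)$, and let $p_t$ be proportional to $w_t$.

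Jensen's inequality gives $\|v_{t-1}\|_1\ge\|w_t\|_1\exp(\lambda\Ex_{p_t}[\ell_{t-1}])$. Also $\|v_t\|_1\le\|w_t\|_1\exp(\lambda\Ex_{p_t}[u_t])$. Therefore
\[
\ln\|v_T\|_1\le\ln|\mathcal B|-\lambda\sum_t\big(\Ex_{p_t}[\ell_t]+c_t\big).
\]
On the other hand, $\ln(1+z)\ge z-z^2/2$ for $z\ge0$ gives $\ln v_T(x)\ge-\lambda\sum_t(\ell_t(x)+c_t)-\lambda^2\omega\ell_0(x)$. Compare the two bounds.
\end{proof}

\paragraph*{Routes}
Let $R=E+2$. A box of scale $D$ is \emph{live} if its value in $y^0$ is at most $RD$. All fit boxes are live. The pass changes only live boxes.

Let $\alpha=(v,D,a,b)$ be a live box at an internal node. Put $I=[(u-2)RD,(u+3)RD]\cap[-H,H]$ with $u=\lfloor a/(RD)\rfloor$. The \emph{candidates} of $\alpha$ are the boxes at children of $v$ with scale in $[\eta D,D]$ and both endpoints in $I$. There are at most $Q$ of them. The live ones are the \emph{child boxes} of $\alpha$. For a table $y$ and reals $s,s'$, define the \emph{lookup}
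\[
\hat y_i(s,s')=\min\big\{|s-a'|+y(\beta)+|b'-s'|:\ \beta=(v_i,D',a',b')\text{ is a child box of }\alpha\big\}.
\]
It is $1$-Lipschitz in each argument, unless it is infinite because $v_i$ carries no child box.

A \emph{route} is a sequence $x=(x_0,\dots,x_M)$ in $\Gamma_D\cap I$ with $x_0=a$ and $x_M=b$. There are at most $Q^M$ routes. Let
\[
\cost_y(x)=\sum_{i=1}^M\hat y_i(x_{i-1},x_i),\qquad\Phi_y(\alpha)=\min_x\cost_y(x).
\]
If $y\ge f$, then $\cost_y(x)\ge f(\alpha)$ by~\eqref{eq:sub} and the Lipschitz property of $f$.

\paragraph*{Rounds $1,\dots,T$: The Proxy}
At internal nodes set $y^t(\alpha)=\min(y^{t-1}(\alpha),\Phi_{y^{t-1}}(\alpha))$. Leaves keep their values. The \emph{proxy} is the table $P=\frac1T\sum_{t=0}^{T-1}y^t$. It satisfies $f\le y^T\le P\le y^0$. Since $\Phi_y(\alpha)$ is concave in $y$,
\begin{equation}\label{eq:proxy}
P(\alpha)\le\frac1T\sum_{t=1}^Ty^t(\alpha)+\frac{RD}T\le\Phi_P(\alpha)+\frac{RD}T.
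\end{equation}
The \emph{slope} of a live box is $\theta(\alpha)=(b-a)/P(\alpha)\in[-1,1]$, where $0/0=0$. The box is \emph{frozen} if $P(\alpha)\le|b-a|+\kappa RD$. The proxy of a frozen box is within $\kappa RD$ of the true value. An unfrozen box has $P(\alpha)\ge\kappa RD$ and $|\theta(\alpha)|\le1-\kappa$.

\paragraph*{Bands}
Let $\alpha$ be an unfrozen live box at an internal node, with finite lookups, and write $\theta=\theta(\alpha)$. Define the prefix costs
\[
\phi_0(s)=|s-a|,\qquad\phi_i(s')=\min_{s\in\Gamma_D\cap I}\big(\phi_{i-1}(s)+\hat P_i(s,s')\big).
\]
They are $1$-Lipschitz, and $\phi_M(b)=\Phi_P(\alpha)$. Since $\hat P_i(s,s')\ge|s-s'|$, we have $\phi_i\ge\phi_{i-1}$.

The map $s\mapsto a+\theta\phi_i(s)$ is a contraction. Let $m_i$ be its fixed point, and let $h_i=\phi_i(m_i)$. Thus $m_i=a+\theta h_i$. From $h_i\ge\phi_{i-1}(m_i)\ge h_{i-1}-|\theta|\,|h_i-h_{i-1}|$ we get $0=h_0\le h_1\le\dots\le h_M$.

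\begin{definition}[Band and Active Boxes]\label{def:active}
The \emph{band} of $\alpha$ is the set of routes with $|x_i-m_i|\le M^{-6}RD$ for all $i$. A child box $\beta=(v_i,D',a',b')$ is \emph{active} for $\alpha$ if it is unfrozen, $D'\ge D/M^2$, and
\[
|\theta(\beta)-\theta|\le M^{-3},\qquad|a'-m_{i-1}|\le RD',\qquad h_i-h_{i-1}\ge\tfrac12\kappa RD',\qquad h_i\le2RD.
\]
All other boxes $\alpha$ have an empty band and no active child boxes.
\end{definition}

\paragraph*{Rounds $T+1,\dots,2T$: Following the Band}
For tables $y,y'$, let $y|y'$ agree with $y$ on the active child boxes of $\alpha$ and with $y'$ on the others. For $t\ge T$, define the loss $\ell_t(x)=\cost_{y^t|y^{t-1}}(x)$ on the band. Apply Lemma~\ref{lem:learn} to $\ell_T,\dots,\ell_{2T}$ with $\lambda=M^3/(RD)$. This gives distributions $p_t$ for $t>T$, each determined by the tables up to $y^{t-1}$.

Given these tables, the \emph{ideal values} of round $t$ are defined bottom-up on live boxes. At leaves, $G^t(\alpha)=f(\alpha)$. At internal nodes,
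\begin{equation}\label{eq:ideal}
G^t(\alpha)=\min\Big\{y^{t-1}(\alpha),\ \ \Phi_{y^{t-1}}(\alpha),\ \ \Ex_{x\sim p_t}\big[\cost_{G^t|y^{t-1}}(x)\big]\Big\},
\end{equation}
where the last term is omitted if the band is empty. Section~\ref{sec:sample} constructs a table $y^t\le y^{t-1}$ such that, w.h.p.,
\begin{equation}\label{eq:official}
G^t(\alpha)\le y^t(\alpha)\le G^t(\alpha)+2\eta D\qquad\text{for all live boxes }\alpha.
\end{equation}

\subsection{Correctness of a Pass}\label{sec:correct}
\begin{lemma}\label{lem:pass}
If~\eqref{eq:official} holds in all rounds $t>T$, then $y^{2T}$ has excess $E/2$.
\end{lemma}

By induction, $G^t\ge f$ and $y^t\ge f$. For the upper bound, fix a fit box $\alpha_*$ of scale $D_*$. We follow an optimal alignment down the subtree of its node. Constants in $O(\cdot)$ are absolute in this subsection.

\begin{lemma}[Comparison Boxes]\label{lem:comp}
There are fit boxes $\alpha_w$, of scale $D_w$, at all nodes $w$ of the subtree, with $\alpha_*$ at its root, such that the following holds.
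\begin{enumerate}
\item For internal $w$, the boxes $\alpha_1,\dots,\alpha_M$ at its children are child boxes of $\alpha_w$, and their scales sum to at most $5D_w$. There is a route $x^w$ such that the endpoints of $\alpha_i$ are within $2\eta D_w$ of $x^w_{i-1}$ and $x^w_i$, respectively.
\item On each level, $\sum_wD_w\le7D_*$.
\item On each antichain, $\sum_wf(\alpha_w)\le f(\alpha_*)+O(d\eta D_*)$ and $\sum_wD_w=O(D_*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $\alpha_w$ at depth $j$, take $s_0,\dots,s_M$ with equality in~\eqref{eq:sub}, and let $e_i$ be the $i$-th summand. Let $D_i$ be the least power of two that is at least $\max(e_i/c_j,\eta D_w)$. Then $D_i\le D_w$ and $D_i\le2e_i+\eta D_w$. Obtain $\alpha_i$ by rounding $s_{i-1},s_i$ to $\Gamma_{D_i}$, and obtain $x^w$ by rounding all $s_i$ to $\Gamma_{D_w}$. All these points are within $3D_w$ of $s_0$. Since $|f(\alpha_i)-e_i|\le2\eta D_i$, the box $\alpha_i$ is fit. This proves the first item.

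Let $F_j$ and $S_j$ be the sums of $f(\alpha_w)$ and $D_w$ on level $j$ of the subtree. Then $F_{j+1}\le F_j+2\eta S_{j+1}$ and $S_{j+1}\le2F_j+M\eta S_j$. As $F_0\le2D_*$, induction gives $F_j\le(2+14\eta j)D_*\le3D_*$ and $S_j\le7D_*$.

The rounding errors in the whole subtree thus total $O(d\eta D_*)$, which gives the first bound for antichains. The second follows by summing $D_i\le2f(\alpha_i)+5\eta D_w$.
\end{proof}

At an internal node $w$, we index quantities at its children by $i$. Let $\rho_w=RD_w/T\ge8M\eta D_w$. By the first item, for every table $y$,
\begin{equation}\label{eq:round}
\hat y_i(x^w_{i-1},x^w_i)\le y(\alpha_i)+4\eta D_w.
\end{equation}

\begin{lemma}[Most Nodes Are Good]\label{lem:good}
Call an internal node $w$ with unfrozen $\alpha_w$ \emph{good} if $x^w$ lies in the band and every unfrozen $\alpha_i$ with $D_i\ge D_w/M^2$ is active. Call it \emph{bad} otherwise. Then $\sum_{w\text{ bad}}D_w=O(dD_*/M)$.
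\end{lemma}
\begin{proof}
Write $P_w=P(\alpha_w)$ and $\theta_w=\theta(\alpha_w)$. At any internal node $w$, let $\Pi_i=P_1+\dots+P_i$ and define
\[
g_w=\Pi_M-P_w+2\rho_w,\qquad V_w=\sum_iP_i(\theta_i-\theta_w)^2,\qquad\dev_w=\sum_iP_i|\theta_i-\theta_w|+g_w+2\rho_w.
\]
By~\eqref{eq:proxy} and~\eqref{eq:round}, $g_w\ge0$.

\emph{The total deviation is small.} The sum of the $g_w$ telescopes, and the proxies at the leaves total at most $7RD_*$. Since $T\le d$, we get $\sum_wg_w=O(dRD_*/T)$.

The product $\theta_iP_i$ is the difference of the endpoints of $\alpha_i$. Hence
\begin{equation}\label{eq:shift}
\Big|x^w_i-x^w_0-\sum_{j\le i}\theta_jP_j\Big|\le\rho_w.
\end{equation}
In particular, $|\theta_wP_w-\sum_i\theta_iP_i|\le\rho_w$. Expanding the square in $V_w$ gives
\[
V_w\le\sum_iP_i\theta_i^2-P_w\theta_w^2+g_w+2\rho_w.
\]
This telescopes too, so $\sum_wV_w=O(dRD_*/T)$. Since $\sum_wP_w=O(dRD_*)$, Cauchy--Schwarz yields $\sum_w\dev_w=O(dRD_*/\sqrt T)=O(dRD_*/M^8)$. By Markov's inequality, it suffices to show that $w$ is good whenever $\alpha_w$ is unfrozen and $\dev_w\le M^{-7}RD_w$.

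\emph{Small deviation implies good.} By~\eqref{eq:round}, $\phi_i(x^w_i)\le\Pi_i+\rho_w$. Completing a cheapest prefix along $x^w$ and using~\eqref{eq:proxy} gives $P_w-\rho_w\le\phi_i(x^w_i)+\Pi_M-\Pi_i+\rho_w$, that is, $\phi_i(x^w_i)\ge\Pi_i-g_w$. Together with~\eqref{eq:shift},
\[
|x^w_i-x^w_0-\theta_w\phi_i(x^w_i)|\le\dev_w.
\]
The contraction has ratio at most $1-\kappa$. Therefore $|x^w_i-m_i|\le\dev_w/\kappa$, and hence $|h_i-\Pi_i|\le2\dev_w/\kappa$. Both bounds are at most $M^{-6}RD_w/2$. So $x^w$ lies in the band, and $h_i\le P_w+g_w+M^{-6}RD_w\le2RD_w$.

Let $\alpha_i$ be unfrozen with $D_i\ge D_w/M^2$. Then $P_i\ge\kappa RD_i$, and so
\[
|\theta_i-\theta_w|\le\frac{\dev_w}{P_i}\le\frac{M^{-5}}\kappa\le M^{-3},\qquad h_i-h_{i-1}\ge P_i-M^{-6}RD_w\ge\tfrac12\kappa RD_i.
\]
Its first endpoint is within $M^{-6}RD_w+2\eta D_w\le RD_i$ of $m_{i-1}$. Thus $\alpha_i$ is active.
\end{proof}

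\begin{proof}[Proof of Lemma~\ref{lem:pass}]
Sums over $t$ range from $T+1$ to $2T$. Let $U_w=T\cdot P(\alpha_w)$ if $\alpha_w$ is frozen, and $U_w=\sum_ty^t(\alpha_w)$ otherwise. In all cases,
\[
\sum_ty^t(\alpha_w)\le U_w\qquad\text{and}\qquad\sum_ty^{t-1}(\alpha_w)\le U_w+RD_w.
\]
For frozen boxes, the second bound holds without the term $RD_w$. We distinguish three kinds of nodes.

\emph{If $\alpha_w$ is frozen or $w$ is a leaf,} then $U_w\le T(f(\alpha_w)+\kappa RD_w)$.

\emph{If $w$ is bad,} we use the second term of~\eqref{eq:ideal}. With~\eqref{eq:official} and~\eqref{eq:round}, it gives $U_w\le\sum_iU_i+O(RD_w)$.

\emph{If $w$ is good,} we use the third term. Since $G^t\le y^t$, it gives $y^t(\alpha_w)\le\Ex_{p_t}[\ell_t]+2\eta D_w$. The losses decrease with $t$. Lookups are $1$-Lipschitz, so each loss varies by at most $\omega=4M^{-5}RD_w$ over the band. Also $\ell_T(x^w)\le6RD_w$. The additive term in Lemma~\ref{lem:learn} is therefore at most $(\ln Q+24)RD_w/M^2\le RD_w/M$.

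In $\ell_t(x^w)$, an inactive $\alpha_i$ contributes its value from round $t-1$. Such a box is either frozen or has scale below $D_w/M^2$, so the delay costs at most $RD_w/M$ in total. The rounding errors total $O(TM\eta D_w)=O(D_w/M)$. Hence $U_w\le\sum_iU_i+O(RD_w/M)$.

Unfold these inequalities from $\alpha_*$ until each branch meets a frozen box or a leaf. The stopping nodes form an antichain. By Lemmas~\ref{lem:comp} and~\ref{lem:good},
\[
T\cdot y^{2T}(\alpha_*)\le T\big(f(\alpha_*)+O(\kappa RD_*)\big)+O(dRD_*/M).
\]
As $d/(MT)\le M^{-1/2}$, the new excess is $O(\kappa R)$. Finally, $R\le5E/\eps$, so this is at most $E/2$ by the choice of $\kappa$.
\end{proof}

\subsection{Evaluating a Round by Sampling}\label{sec:sample}
For nonnegative numbers, write $Z\approx_\mu G$ if $|\sqrt Z-\sqrt G|\le\sqrt\mu$. This holds whenever $|Z-G|\le\mu$. The relation is preserved by adding a nonnegative constant to both sides and by taking minima. It is also preserved by convex combinations, by the triangle inequality in $L^2$.

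For sums we use a randomized multilevel Monte Carlo estimator. Such telescoping estimators are standard in simulation~\cite{Gil08,RG15}, also for nested expectations~\cite{SW23}. What we need here is that the error measure reproduces itself, however unevenly the sum is distributed.

\begin{lemma}[Square-Root Sampling]\label{lem:sqrt}
Let $G_1,\dots,G_M\ge0$ have sum $G$. Let $J=\log_2M$ and $\mu_j=2^{-j}\mu/(1280J)$ for $0\le j\le J$. Fix numbers $Z_{i,j}\approx_{\mu_j}G_i$. With probability at least $0.9$, one can compute $Z\approx_\mu G$ by reading a random subset of the $Z_{i,j}$. The subset is chosen independently of the values, and it contains $Z_{i,j}$ with probability at most $2^{1-j}$.
\end{lemma}
\begin{proof}
Let $Z'_{i,j}=\max(0,\sqrt{Z_{i,j}}-\sqrt{\mu_j})^2$. Then $0\le G_i-Z'_{i,j}\le4\sqrt{\mu_jG_i}$. Draw independent bits $\xi_{i,j}$ with mean $2^{-j}$, and compute
\[
Z=\sum_i\Big(Z'_{i,0}+\sum_{j=1}^J2^j\xi_{i,j}\,(Z'_{i,j}-Z'_{i,j-1})\Big).
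\]
The mean of $Z$ is $\sum_iZ'_{i,J}$. By Cauchy--Schwarz, this is within $4\sqrt{\mu_JMG}\le\sqrt{\mu G}/2$ of $G$. The variance is at most $\sum_i\sum_{j\ge1}2^j\cdot32\mu_jG_i=\mu G/40$. By Chebyshev's inequality, $|Z-G|\le\sqrt{\mu G}$ with probability at least $0.9$. In that case $\max(0,Z)\approx_\mu G$.
\end{proof}

\paragraph*{Estimators}
Fix a round $t>T$ and condition on all earlier tables. An \emph{estimator} $(v,t,\mu)$ is a randomized object that answers queries for live boxes $\alpha$ at $v$. Each answer satisfies $Z\approx_\mu G^t(\alpha)$ with probability at least $1-\pi$. Here $\pi=1/(10(J+1)N)$, where $N\le Q$ bounds the number of candidates of a box. An estimator uses the same random choices for all queries. Different estimators use independent choices.

If $RD\le\mu$, the estimator answers $0$. This is correct because $G^t(\alpha)\le RD$. Otherwise, if $v$ is a leaf, it answers $\min(\tilde f(a,b),RD)$, using its own surrogate with error $\mu$.

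Let $v$ be internal. The first two terms of~\eqref{eq:ideal}, the band and $p_t$ are computed from earlier tables by enumerating routes. The third term equals $\sum_iG_i$, where $G_i$ is the expectation under $p_t$ of the $i$-th lookup.

One \emph{trial} has its own bits $\xi_{i,j}$ and its own estimators $(v_i,t,\mu_j)$. It defines $Z_{i,j}$ like $G_i$, but takes the values of the active child boxes from the estimator $(v_i,t,\mu_j)$. With probability at least $0.9$, all these answers are accurate. Then $Z_{i,j}\approx_{\mu_j}G_i$, because $G_i$ is built from them by adding constants, taking minima and averaging. The trial applies Lemma~\ref{lem:sqrt}, querying only the estimators whose values it reads. Since the answers are independent of the bits, it succeeds with probability at least $0.8$. The estimator uses the median of $O(\log(1/\pi))$ trials as the third term.

\paragraph*{The Table $y^t$}
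For each node $v$ and scale $D$, take $O(\log n)$ estimators $(v,t,\mu)$ with $\mu=\eta^2D/(9R)$. For a live box $\alpha$ at $v$ of scale $D$, let $Z$ be the median of their answers. W.h.p., $|Z-G^t(\alpha)|\le2\sqrt{\mu RD}+\mu\le\eta D$. We set $y^t(\alpha)=\min(y^{t-1}(\alpha),Z+\eta D)$.

There are polynomially many boxes and rounds, so~\eqref{eq:official} holds throughout w.h.p. By Lemma~\ref{lem:pass}, the final table has excess $\eps/2$. This proves the correctness part of Lemma~\ref{lem:bp}.

\subsection{Running Time}\label{sec:time}
Number the rounds of all passes consecutively. Their total number is $N_0=O(T\log Q)=o(d)$, and
\begin{equation}\label{eq:slack}
Q^{O(N_0)}\cdot(\log\log n)^{O(d)}=n^{o(1)}.
\end{equation}
A \emph{slice} is the part of one table at one node and one scale $D$. Its entries are stored once computed. An \emph{object} is a slice, an estimator, a call of \textsc{Seed}, or a surrogate request. Its \emph{precision} is $D$ for a slice and $\mu$ otherwise, and its \emph{load} is the reciprocal of its precision. All precisions are at most $D_0\le k$.

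An object of precision $\mu$ does nontrivial work only on boxes of scale at least $\mu/R$. A node has at most $Qk/\mu$ such boxes, and each takes $Q^M=n^{o(1)}$ local work. Hence each object takes time $\Ohat(k)$ times its load, apart from opening nodes and from the terms $O((RD)^2)$ for evaluating leaf boxes.

\begin{lemma}[Load]\label{lem:load}
At every node $w$, the expected total load of the objects used is $\Ohat(1/D_0)$.
\end{lemma}
\begin{proof}
We overestimate by letting every object use everything it could need for any query. In particular, an estimator of precision $\mu$ uses all earlier slices of scale at least $\eta\mu/R$ at its node and its children. The resulting relation depends only on the random choices.

Consider chains of uses that start at the slice of $\alpha_0$ and follow the tree path to $w$. There are three kinds of steps. For each, we bound the expected total load of the targets relative to the load of the source.
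\begin{enumerate}
\item From an estimator to estimators at the next node. The ratio is $O(\log\frac1\pi)\sum_j2^{1-j}\mu/\mu_j=(\log\log n)^{O(1)}$. A chain has at most $d$ such steps.
\item From \textsc{Seed} to \textsc{Seed}. The ratio is $\polylog(n)$ by Lemma~\ref{lem:psl}. A chain has at most $\lceil d/\log\log n\rceil$ such steps, which contribute $2^{O(d)}$ together.
\item All other steps. The ratio is at most $Q$. A chain has $O(N_0)$ such steps, because the round decreases whenever it enters a slice.
\end{enumerate}
Different steps of a chain use independent random choices, so the ratios multiply. There are $2^{O(d)}$ ways to order the kinds of steps. The claim follows from~\eqref{eq:slack}.
\end{proof}

To bound the cost of evaluating leaf boxes, give each box of scale $D$ the \emph{weight} $D^2$. Within a pass, group the unfrozen live boxes into \emph{cells} according to the tuple
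\[
\big(v,\ D,\ \lfloor a/(RD)\rfloor,\ \lfloor M^3\theta(\alpha)\rfloor\big).
\]
A cell contains at most $Q$ boxes. We give it weight $D^2$ as well.

\begin{lemma}[Cells]\label{lem:cells}
The active child boxes of all boxes in a cell of weight $D^2$ lie in cells of total weight $O(\kappa^{-3}\log M)\cdot D^2$.
\end{lemma}
\begin{proof}
Boxes in one cell have the same interval $I$ and the same lookups. Fix one of the $O(\log M)$ scales $D'\in[D/M^2,D]$, and let $\delta=\kappa^2RD'/32$. Divide the cell into $O(\kappa^{-2}D/D')$ groups in which the first endpoints differ by at most $\delta$. Fix a group and a representative of it, whose data we mark with a tilde.

Suppose that a box $\alpha$ in the group has an active child box of scale $D'$ at $v_i$. We have $|\phi_j-\tilde\phi_j|\le\delta$ for all $j$. For $j\le i$ we have $h_j\le2RD$, and therefore $|\theta-\tilde\theta|\,h_j\le2RD'/M\le\delta$. It follows that
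\[
|h_j-\tilde h_j|\le\delta+|m_j-\tilde m_j|\qquad\text{and}\qquad|m_j-\tilde m_j|\le2\delta+(1-\kappa)|h_j-\tilde h_j|.
\]
Hence $|h_j-\tilde h_j|\le\kappa RD'/8$ and $|m_j-\tilde m_j|\le RD'$.

By Definition~\ref{def:active}, $\tilde h_i-\tilde h_{i-1}\ge\kappa RD'/4$ and $\tilde h_i\le3RD$. Since $\tilde h$ is nondecreasing, at most $12D/(\kappa D')$ indices $i$ qualify. For each of them, the child box has its first endpoint within $2RD'$ of $\tilde m_{i-1}$ and its slope within $2M^{-3}$ of $\tilde\theta$. This leaves $O(1)$ cells. Over all groups, we get $O(\kappa^{-3}(D/D')^2)$ cells, each of weight $D'^2$.
\end{proof}

\begin{lemma}[Weight]\label{lem:weight}
If all tables satisfy $y\ge f$, then the boxes that are ever evaluated have total weight $\Ohat(k^2)$.
\end{lemma}
\begin{proof}
Evaluating a box in some round triggers two kinds of evaluations: of its active child boxes in the same round, and of itself or its candidates in earlier rounds. A sequence of such steps starting at $\alpha_0$ has at most $d$ steps of the first kind and $N_0$ of the second. Fix the order of the kinds and the set of rounds visited. There are $2^{O(d)}$ choices.

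A step of the second kind multiplies the total weight of the reached boxes by at most $Q$. At the start of a maximal run of steps of the first kind, replace each box by its cell. By Lemma~\ref{lem:cells}, each step of the run multiplies the weight of the cells by $O(\log\log n)$. Passing back to boxes at the end of the run costs a factor $Q$. The initial weight is $D_0^2\le k^2$, so~\eqref{eq:slack} gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bp}]
Only the running time remains. The tree has $O(M(1+|X|/H))$ nodes. By Lemma~\ref{lem:load}, the objects take expected time $\Ohat((|X|+k)/D_0)$. Opening nodes takes time $\Ohat(k(B+k))$ by Lemma~\ref{lem:surr}.

Every estimator at a leaf descends from one of the $\polylog(n)$ slices at its ancestors, with branching $(\log\log n)^{O(1)}$ per level along the path. So a leaf has $n^{o(1)}$ estimators. Each of them evaluates a leaf box at most once, at an extra cost of at most $Q$ times its weight. By Lemma~\ref{lem:weight}, these evaluations take time $\Ohat(k^2)$ w.h.p. They always take polynomial time, so the failure event does not affect the expectation.
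\end{proof}

\section{Conditional Lower Bound}\label{sec:lower}
SETH~\cite{IP01} for randomized algorithms asserts that for every $\delta>0$ there is a width $w$ such that $w$-SAT on $r$ variables has no randomized $O(2^{(1-\delta)r})$-time algorithm.

We first build gadgets that test orthogonality with a gap close to $3$. They follow the approach of deriving gaps from algebraic communication protocols~\cite{AW09,ARW17,Rub18}, in the interactive form of~\cite{CGLRR19}. Edit distance simulates the prover by choosing shifts. The use of shifts and of quotients of the Hamming cube is inspired by~\cite{KN06,AKO10}. We then arrange the gadgets so that a single shift encodes an assignment.

\subsection{Simulating Averages and Minima}
For a string $x$ of length $\ell$, let $[x]=SxS'$. Here $S$ and $S'$ are fixed strings of length $\ell$ that together consist of $2\ell$ distinct fresh symbols.

\begin{lemma}[Wrapping]\label{lem:wrap}
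If all $x_i$ and $y_j$ have length $\ell$, then
\[
\ED([x_1]\cdots[x_N],[y_1]\cdots[y_N])\ge\sum_i\min_j\ED(x_i,y_j).
\]
\end{lemma}
\begin{proof}
Cut an optimal alignment into one part for each $[x_i]$. A part of cost at least $\ell$ pays for its summand. A cheaper part matches a symbol of $S$ into some $[y_j]$, and a symbol of $S'$ into some $[y_{j'}]$ with $j'\ge j$. Between these two matches, the aligned fragments differ in length by $3\ell(j'-j)$, so $j'=j$. Removing their common prefix and suffix shows that the part costs at least $\ED(x_i,y_j)$.
\end{proof}

A function $F(a,b)$ has an \emph{$(\ell,\lambda,\gamma)$-embedding} if there are strings $x_a,y_b$ of length $\ell$ with
\[
\lambda F(a,b)\le\ED(x_a,y_b)\le\lambda(F(a,b)+\gamma).
\]
Hamming distance on $\F_q^m$ has an $(m,1,0)$-embedding, obtained by tagging each symbol with its position.

\begin{lemma}[Closure]\label{lem:closure}
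Let $q$ be prime and let $F$ have an $(\ell,\lambda,\gamma)$-embedding. For $z\in\F_q$, let $a\mapsto a_z$ and $b\mapsto b_z$ be arbitrary maps into the two domains of $F$.
\begin{enumerate}
\item The function $\frac1q\sum_zF(a_z,b_z)$ has a $(3q\ell,q\lambda,\gamma)$-embedding.
\item Suppose that $F(a_g,b_h)$ depends only on $a$, $b$ and $h-g$. Then, for every integer $\Lambda\ge1$, the function $\min_{g,h}F(a_g,b_h)$ has a $(3\Lambda q\ell,\ \Lambda q\lambda,\ \gamma+6\ell/(\Lambda\lambda))$-embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, tag the symbols of $x_{a_z}$ and $y_{b_z}$ with $z$, wrap, and concatenate over $z$. Strings with different tags are at distance $\ell$. By Lemma~\ref{lem:wrap} and subadditivity, the resulting distance is exactly $\sum_z\ED(x_{a_z},y_{b_z})$.

For the second, concatenate $[x_{a_g}]$ for $g=0,\dots,\Lambda q-1$, reading $g$ modulo $q$, and do the same for $[y_{b_h}]$. Lemma~\ref{lem:wrap} gives the lower bound. For the upper bound, let $s\in[0\dd q)$ be an optimal difference and align block $g$ with block $g+s$. The unaligned blocks cost at most $6q\ell$.
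\end{proof}

\subsection{Orthogonality Gadgets}
\begin{lemma}\label{lem:gadget}
Given $a\in\{0,1\}^{2^l}$ one can construct a string $x_a$, and given $b\in\{0,1\}^{2^l}$ a string $y_b$, in time $2^{\poly(l)}$, with the following properties as $l\to\infty$. All strings have the same length. For some computable $\lambda\ge1$, we have $\ED(x_a,y_b)\le(1+o(1))\lambda$ if $a$ and $b$ are orthogonal, and $\ED(x_a,y_b)\ge(3-o(1))\lambda$ otherwise.
\end{lemma}
\begin{proof}
Fix a prime $q\in[l^2,2l^2]$. For $j=0,\dots,l$, we define a function $F_j((a,u),(b,v))$ with $a,b\in\F_q^{2^j}$ and $u,v\in\F_q$. It takes values in $[1,3]$ and depends on $u,v$ only through $v-u$. It equals $1$ if $\langle a,b\rangle=v-u$, and it is at least $3-4j/q$ otherwise.

\emph{The base case.} Take the bipartite graph with a copy of $\F_q^2\cup\{*\}$ on each side. Join $(a,u)$ to $(b,v)$ if $ab=v-u$, and join each $*$ to the whole opposite side. Let $F_0$ be the distance in this graph. It is $1$ if $ab=v-u$ and $3$ otherwise.

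Orient the $m=O(q^4)$ edges. For each vertex $\alpha$, fix a unit flow $\pi_\alpha\in\F_q^m$ from a common root to $\alpha$. Let $\zeta_1,\zeta_2,\dots$ be a basis of the circulations. As the coefficients $g_i,h_i$ vary, the difference of
\[
\pi_\beta+\sum_ih_i\zeta_i\qquad\text{and}\qquad\pi_\alpha+\sum_ig_i\zeta_i
\]
ranges over all unit flows from $\alpha$ to $\beta$. The support of such a flow connects $\alpha$ to $\beta$, and a shortest path carries one. So the least Hamming distance between the two vectors is $F_0(\alpha,\beta)$. This distance depends on the coefficients only through the differences $h_i-g_i$. Hence $F_0$ arises from Hamming distance by at most $m$ minimum steps of Lemma~\ref{lem:closure}.

\emph{The inductive step.} This is one round of a sum-check protocol~\cite{LFKN92}. Split $a=(a',a'')$ and $b=(b',b'')$ into halves, and let
\[
F_j((a,u),(b,v))=\min_{g,h,g',h'}\ \frac1q\sum_zF_{j-1}\big((a'+za'',\,g+zu+z^2g'),\ (zb'+b'',\,h+zv+z^2h')\big).
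\]
This takes one average step and two minimum steps. The summand for $z$ tests the equation
\[
\langle a',b''\rangle+z\langle a,b\rangle+z^2\langle a'',b'\rangle=(h-g)+z(v-u)+z^2(h'-g').
\]
If $\langle a,b\rangle=v-u$, some choice of $g,h,g',h'$ satisfies it for all $z$. Otherwise, every choice satisfies it for at most two values of $z$, and the lower bound drops by at most $4/q$.

\emph{Orthogonality.} Index the coordinates by $e\in\{0,1\}^l$. For $\rho\in\F_q^l$, let $a^\rho$ have coordinates $a_e\prod_i\rho_i^{e_i}$. Then $\langle a^\rho,b\rangle$ is a multilinear polynomial in $\rho$. It is identically zero if $a$ and $b$ are orthogonal. Otherwise, it vanishes on at most an $l/q$ fraction of the points. Let $F(a,b)$ be the average of $F_l((a^\rho,0),(b,0))$ over $\rho$, which takes $l$ average steps. Then $F=1$ on orthogonal pairs, and $F\ge3-6l/q=3-o(1)$ on all others.

We used $L=O(q^4)$ steps in total. The ratio $\ell/\lambda$ starts at $m$ and triples in each step. With $\Lambda=9^Lm$, the final error is at most $6L/3^L=o(1)$, and the length is at most $m(3\Lambda q)^L=2^{\poly(l)}$.
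\end{proof}

\subsection{The Reduction}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume $\delta<1$. Take a formula of constant width $w$ on $r$ variables. Split the variables into groups of size at most $t=\lceil\log^2r\rceil$, and assign the groups distinct primes $p_g\in[2^t,2^{t+1}]$. An integer $s$ \emph{encodes} the assignment that gives group $g$ the lowest bits of $s\bmod p_g$. By the Chinese remainder theorem, every assignment is encoded by some $s\in[0\dd N_1)$, where $N_1=\prod_gp_g=2^{r+o(r)}$.

We define vectors $a(i)$ and $b(j)$ for integers $i,j$. They have one coordinate for each pair consisting of a clause and a tuple $\sigma$ of residues modulo the at most $w$ primes relevant to that clause.
\begin{itemize}
\item In $a(i)$, the coordinate is $1$ if $\sigma$ lists the residues of $i$.
\item In $b(j)$, it is $1$ if the residues $j-\sigma$ encode values that falsify the clause.
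\end{itemize}
Thus $a(i)$ and $b(j)$ are orthogonal exactly if $j-i$ encodes a satisfying assignment. After padding with zeros, the dimension is $2^l$ with $l=O(\log^2r)$. The strings of Lemma~\ref{lem:gadget} therefore have length $\ell=2^{o(r)}$. Let $N=r\ell N_1$, and define
\[
X=[x_{a(1)}]\cdots[x_{a(N)}],\qquad Y=[y_{b(1)}]\cdots[y_{b(N)}].
\]
If the formula is unsatisfiable, Lemma~\ref{lem:wrap} gives $\ED(X,Y)\ge(3-o(1))N\lambda$. If $s<N_1$ encodes a satisfying assignment, aligning block $i$ with block $i+s$ gives
\[
\ED(X,Y)\le6\ell N_1+(1+o(1))N\lambda=(1+o(1))N\lambda.
\]
Choose a constant $\gamma>0$ with $c(1+\gamma)<3$, and let $k=\lceil(1+\gamma)N\lambda\rceil=2^{r+o(r)}$. Then the $(k,ck)$-gap problem decides satisfiability for large $r$.

The strings have length $3N\ell=k^{1+o(1)}$, so we can extend them by a common suffix to length $n=\lceil k^{1/\tau}\rceil$. Any character can be computed in time $2^{o(r)}$ by constructing a single gadget. We can therefore simulate an $O(k^{1-\delta})$-time algorithm on these strings in time $2^{(1-\delta)r+o(r)}$. Since $\delta$ does not depend on $w$, this contradicts SETH.
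\end{proof}

\end{document}
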